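# Boundedness of exotic Bers slices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K(X)$ be the set of projective structures with discrete holonomy on a compact Riemann surface $X$ of genus $g\ge2$. Its interior is the disjoint union of open sets $B_\lambda(X)$ indexed by integral measured laminations. We show that on $B_\lambda(X)$ the $L^1$ norm of the Schwarzian derivative is at most $C_g(1+\operatorname{Ext}_X(\lambda))$, and that its supremum is asymptotic to $2\pi^2\operatorname{Ext}_X(\lambda)$. In particular, every component of the interior of $K(X)$ is bounded.

## 1. Introduction

Let $X$ be a compact Riemann surface of genus $g\ge 2$. The Schwarzian derivative identifies the projective structures on $X$ with the space $Q(X)$ of holomorphic quadratic differentials, which we equip with the norm $\|\varphi\|=\int_X|\varphi|$. Let $K(X)\subset Q(X)$ be the set of structures with discrete holonomy.

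Shiga and Tanigawa [ST] showed that the holonomy is quasifuchsian on $\operatorname{int}K(X)$, and that each component is biholomorphic to a submanifold of $T_g\times T_g$, where $T_g$ is the Teichmüller space. The proof of the first assertion was completed by Matsuzaki [Ma]. By Goldman's theorem [G], each point of $\operatorname{int}K(X)$ arises by grafting along an integral measured lamination $\lambda$, so that
$$\operatorname{int}K(X)=\bigsqcup_\lambda B_\lambda(X).$$

The set $B_0(X)$ is the Bers slice, which is bounded by the Kraus–Nehari inequality. The other sets are called *exotic Bers slices*. Each contains one point with Fuchsian holonomy [T], and Dumas [D1] determined the asymptotic position of these points. Computer pictures for punctured tori [KSWY] show many small islands, but the developing maps are not univalent and the classical bound is unavailable. This leaves the following questions (see [D2, §5] for the first and third).

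1. Is $B_\lambda(X)$, or at least each of its components, bounded?
2. If so, how far does it extend?
3. Is $B_\lambda(X)$ connected?

We answer the first two. Writing $\operatorname{Ext}_X$ for extremal length, we prove that
$$\|\varphi\|\le C_g\,(1+\operatorname{Ext}_X(\lambda))\qquad\text{for all }X,\ \lambda\text{ and }\varphi\in B_\lambda(X),$$
where $C_g$ depends only on the genus (Theorem 4.4). We also find the sharp asymptotic constant (Theorem 4.5): for fixed $X$,
$$\sup_{\varphi\in B_\lambda(X)}\|\varphi\|=(2\pi^2+o(1))\operatorname{Ext}_X(\lambda)\qquad(\lambda\to\infty).$$
Thus the Fuchsian point is asymptotically a farthest point of its slice. We know of no earlier proof of boundedness, even for a single exotic component.

Our starting point is that a grafted structure bounds a branched covering of $\mathbb H^3$, as in Bromberg's cone manifolds [Br]. One would like to branch along the geodesic representative of $\lambda$. The obstacle is that a pleated surface containing it need not be embedded, as in the wrapping examples of [AC], [Mc] and [I]. In Section 3 we construct a covering which behaves as if it were branched along these geodesics, outside an exceptional set of controlled size. In Section 4 we show that the developing map can fail to be locally univalent on a large scale only where this covering branches.

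**Remark.** We do not settle the third question, and we give neither an explicit value of $C_g$ nor a rate for the term $o(1)$.

## 2. Notation and basic facts

Throughout, $\Gamma=\pi_1X$, and $W:\tilde X\to\hat{\mathbb C}$ is the developing map of $\varphi\in Q(X)$. An *integral lamination* $\lambda$ is a system of disjoint, essential, mutually non-homotopic simple closed curves with positive integer weights. Its length in a metric is the weighted sum of the infimal lengths of the homotopy classes. The extremal length $\operatorname{Ext}_X(\lambda)$ is the supremum of $\text{length}^2/\text{area}$ over conformal metrics on $X$.

### 2.1 Quasifuchsian holonomy and grafting

**Theorem 2.1** ([ST], [Ma]). *The set $\operatorname{int}K(X)$ consists of the structures whose holonomy is an isomorphism onto a quasifuchsian group.*

For such a structure we let $\Gamma$ act on $\mathbb H^3$ by the holonomy. We put $M=\mathbb H^3/\Gamma$ and write $\ell(\cdot)$ for geodesic length in $M$. The limit set is $\Lambda$, and its complementary domains are $\Omega^\pm$, where $\Omega^+/\Gamma$ has the orientation of $X$.

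**Theorem 2.2** (Goldman [G]; see also [I, §2.4]). *The structure is obtained from $\Omega^+/\Gamma$ by $2\pi$-grafting along a unique integral lamination $\lambda$, which depends locally constantly on $\varphi$.*

This defines $B_\lambda(X)$. We need an explicit description of grafting. Replace each curve of weight $k$ by $k$ parallel copies, and let $T$ be the tree dual to the lifts of these curves, with vertex set $V$ and edge set $E$. The ends of the lift corresponding to $e\in E$ divide $\Lambda$ into two open arcs. For an endpoint $u$ of $e$, let $I(u,e)$ be the arc on the side opposite to $u$. For fixed $u$ these arcs are disjoint.

Then $\tilde X$ is the union of the discs $\Omega^+\times\{u\}$, $u\in V$, and $\Omega^-\times\{e\}$, $e\in E$, where incident $u$ and $e$ are glued along a copy of $I(u,e)$. The map $W$ is the projection to the first factor.

### 2.2 The Thurston metric

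A *round disc* $D\subset\tilde X$ is a domain which $W$ maps bijectively onto an open round disc. Let $\rho_D$ be its hyperbolic metric, and let $H(D)\subset\mathbb H^3$ be the open half-space over $W(D)$. The *Thurston metric* is $\rho(x)=\inf_{D\ni x}\rho_D(x)$, and $\mathcal A$ denotes its area on $X$. We use the following facts from [KT] and [KP] (see also [BBB, §2]).

The infimum is attained by a unique disc $D_x$. Let $F(x)$ be the orthogonal projection of $W(x)$ to the plane $\partial H(D_x)$. Then
$$\rho=W^*\nu_{F(x)}\quad\text{at }x,\tag{2.1}$$
where $\nu_y$ is the visual metric from $y$, of area $4\pi$. Recall that $\nu_y\le e^{d(y,y')}\nu_{y'}$. The map $F$ factors as $F_0\circ\kappa$, where $\kappa:(\tilde X,\rho)\to\mathbb H^2$ and $F_0:\mathbb H^2\to\mathbb H^3$ are $1$-Lipschitz and equivariant for a cocompact Fuchsian action on $\mathbb H^2$. The collapsing map $\kappa$ is proper and onto, with connected fibers.

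Let $D(x)$ be the $\rho_{D_x}$-disc of radius $1$ about $x$. It has $\rho$-diameter at most $2$, and by (2.1) the metrics $\rho$ and $\rho_{D_x}$ are uniformly comparable on it. Hence the area of a $\rho$-ball of radius $R$ lies between two positive constants depending only on $R$.

We also have
$$|\varphi|\le\tfrac32\rho^2,\qquad \ell(\lambda)^2\le\mathcal A\operatorname{Ext}_X(\lambda),\qquad \rho^2\le(1+2\|\varphi\|_\infty)\rho_X^2,\tag{2.2}$$
where $\rho_X$ is the hyperbolic metric of $X$. The first inequality is the Kraus–Nehari bound for the inverse of $W|D_x$. The second holds because $F$ is $1$-Lipschitz. The third is Anderson's theorem [BBB, Theorem 2.1].

**Theorem 2.3** (Tanigawa, Dumas). *Fix $X$. Then $\mathcal A=(2+o(1))\|\varphi\|$ as $\varphi\to\infty$. Each $B_\lambda(X)$ contains a point $c_\lambda$ with Fuchsian holonomy, and $\|c_\lambda\|=(2\pi^2+o(1))\operatorname{Ext}_X(\lambda)$ as $\lambda\to\infty$.*

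Indeed, let $\mu$ be the bending lamination of $F_0$. Then $\mathcal A=\operatorname{Ext}_X(\mu)+O(1)$ by [T, Theorem 3.4], and $2\|\varphi\|=\operatorname{Ext}_X(\mu)+O(1+\operatorname{Ext}_X(\mu)^{1/2})$ by [D1, Theorem 1.1]. The point $c_\lambda$ has $\mu=2\pi\lambda$.

The next lemma is a variant of Bridgeman's bound on average bending [B].

**Lemma 2.4.** *There is an absolute constant $R_1$ such that the points $x$ for which $W$ is injective on $B_\rho(x,R_1)$ have $\rho$-area at most $C(g)$ in $X$.*

*Proof.* Let $x$ be such a point. By (2.1), a subset of $\kappa^{-1}B(\kappa(x),2)$ on which $W$ is injective has area at most $4\pi e^4$.

Suppose that the connected set $\kappa^{-1}B(\kappa(x),1)$ leaves $B_\rho(x,R_1)$, where $R_1$ is an integer. It then contains points at distances $0,1,\dots,R_1-1$ from $x$. The balls of radius $1/2$ about them are disjoint and lie in $B_\rho(x,R_1)\cap\kappa^{-1}B(\kappa(x),2)$. This is impossible for large $R_1$.

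So $\kappa^{-1}B(\kappa(x),1)$ has area at most $4\pi e^4$. Push forward by $\kappa$ the area measure on the set in question. Every ball of radius $1/2$ has measure at most $4\pi e^4$, and averaging over the quotient hyperbolic surface proves the lemma. ∎

### 2.3 Random triangulations

We need triangulations of bounded geometry even when $M$ has very short geodesics, so we make them invariant only in law.

Fix, once and for all, closed oriented hyperbolic manifolds of dimensions $2$ and $3$. Give them geodesic triangulations with simplices of diameter at most $1$ and oriented edges. Lift these to $\mathbb H^2$ and $\mathbb H^3$, and move them by independent random isometries, distributed by Haar measure modulo the two lattices. This gives random triangulations $\mathcal L$ of $\mathbb H^2$ and $\mathcal K$ of $\mathbb H^3$, whose joint law is invariant under all orientation preserving isometries. The expected number of vertices of $\mathcal K$ in a set is $\theta$ times its volume, for a constant $\theta>0$.

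All constructions below are measurable, and are *equivariant* when $\Gamma$ acts also on $(\mathcal L,\mathcal K)$. The *mass* of an equivariant collection of objects lying over points of $\mathbb H^3$ is the expected number of them over a fundamental domain.

We use the *mass transport principle* (cf. [BS]). If weight is sent from points of $\tilde X$ to such objects by an equivariant rule, then the expected weight leaving a fundamental domain of $\tilde X$ equals the expected weight arriving over a fundamental domain of $\mathbb H^3$. Both are the sum over $\gamma\in\Gamma$ of the expected weight sent from the first domain to the $\gamma$-translate of the second.

## 3. A branched covering of hyperbolic space

Fix $\varphi\in B_\lambda(X)$ and an integer $N\ge3$. In this section $C$ denotes constants depending only on $g$ and $N$.

Choose a pleated surface $Y\to M$ realizing $\lambda$ (see [CEG]; any pleated surface will do if $\lambda=0$). It lifts to an equivariant $1$-Lipschitz map $f:\mathbb H^2\to\mathbb H^3$, where $Y=\mathbb H^2/\Gamma$. This map is a quasi-isometric embedding and extends to a homeomorphism $\partial\mathbb H^2\to\Lambda$. It sends the lift of $\lambda$ corresponding to $e\in E$ isometrically onto a geodesic $e^*$.

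A *collar* is a component of $\{\operatorname{inj}_Y<1/2\}$. Let $w$ be the sum of the widths of the collars whose cores are crossed by $\lambda$. Then $w\le\ell(\lambda)$.

For $y\notin f(\mathbb H^2)$, let $n_0(y)$ be the intersection number of $f$ with a path from $\Omega^+$ to $y$. We choose orientations so that $n_0=1$ near $\Omega^-$. Values other than $0$ and $1$ can occur, but only in the following way.

**Lemma 3.1.** *If a component $U$ of $\mathbb H^3\setminus f(\mathbb H^2)$ has non-cyclic stabilizer, then $n_0\in\{0,1\}$ on $U$.*

*Proof.* The stabilizer contains elements $\gamma_1,\gamma_2$ whose axes in $\mathbb H^2$ cross. Choose $\gamma_i$-invariant paths $l_i$ in $U$. Identify $\mathbb H^3$ equivariantly with $\mathbb H^2\times\mathbb R$, with $\Omega^+$ at $+\infty$. Let $A_i$ be the singular half-plane swept out by the upward vertical rays from $l_i$. After a small perturbation, all maps are smooth and transverse.

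Since $f$ misses $l_i$, the preimage $f^{-1}(A_i)$ is a $\gamma_i$-invariant $1$-cycle with compact quotient. Every upward ray from $U$ has intersection number $-n_0$ with $f$. Hence this quotient represents $\pm n_0$ times $\gamma_i$ in the homology of $A_i/\langle\gamma_i\rangle$, and therefore in that of $\mathbb H^2/\langle\gamma_i\rangle$. The two cycles thus have intersection number $\pm n_0^2$.

Their intersection points are the points where $f$ meets $A_1\cap A_2$. This set consists of one upward ray, starting in $U$, for each crossing of the projections of $l_1$ and $l_2$ to $\mathbb H^2$. The signs of these crossings add up to $\pm1$. So $n_0^2=|n_0|$. Downward rays give $(1-n_0)^2=|1-n_0|$ in the same way, and the two equations force $n_0\in\{0,1\}$. ∎

The *label* of a point of $\mathbb H^2$ off the lifts of $\lambda$ is the vertex of $T$ given by its complementary region. The label of a triangle of $\mathcal L$ is that of its barycenter.

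Let $f'$ be the map which agrees with $f$ at the vertices of $\mathcal L$ and sends each triangle to a geodesic triangle. Then $d(f,f')\le1$, and almost surely $\mathcal K$ is transverse to $f'$. Define $n$ for $f'$ as $n_0$ was defined for $f$. We have $n=n_0$ outside the $1$-neighborhood of $f(\mathbb H^2)$.

Put $R=N+2$. Call $y$ *active* if $d(y,f(\mathbb H^2))<R$ or $n_0(y)\notin\{0,1\}$. Let $m(y)$ be the number of triangles whose $f'$-images meet the closed ball $B(y,N)$. Let $J(y)$ be the number of distinct labels among them.

**Lemma 3.2.** *There is a function $h\ge0$ on $M$, independent of $\mathcal L$, such that $\int_Mh\le C(1+w)$ and*
$$(1+m(y)+|n(y)|)\,(1+J(y))\le h(y)$$
*at every active point $y$ off the image of $f'$.*

*Proof.* Let $a(y)$ be the area of $f^{-1}(B(y,R))$. Then $J\le m\le Ca$, and $\int_Ma\le C$ by Fubini's theorem. The same identity with a larger radius shows that the $(R+1)$-neighborhood of $f(Y)$ in $M$ has volume at most $C$.

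*The active volume.* Let $\psi=\min(1,d(\cdot,f(Y)))$ where $n_0\notin\{0,1\}$, and $\psi=0$ elsewhere. This is a Lipschitz function on $M$ with compact support. By Lemma 3.1, each component of $\{\psi>0\}$ carries a unit vector field of divergence $2$, namely the gradient of a Busemann function at a fixed point of its cyclic group. Thus $2\int\psi\le\int|\nabla\psi|\le C$. It follows that the active part of $M$ has volume at most $C$.

*Tubes and collars.* Each point of $Y$ outside the collars is the base point of two non-commuting loops of length at most some $L_g$. By the Margulis lemma we can choose $\epsilon=\epsilon(g,N)$ so that, if $\operatorname{inj}_M(y)<\epsilon$, all elements moving $y$ by at most $4R+L_g+1$ lie in one cyclic group. Call the components of $\{\operatorname{inj}_M<\epsilon\}$ *tubes*, and their complement the *thick part*. The thick part is connected, and $a\le C$ there.

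If $y$ lies in a lifted tube, then $f^{-1}(B(y,R))$ is empty or lies in the lifted collar with the same stabilizer. Call the tube *crossed* if such a collar exists and $\lambda$ crosses its core. Any other lifted collar contains at most two labels. Hence $J\le C$ outside the crossed tubes.

*The degree.* The function $n$ varies by at most $m(y)$ on $B(y,3)$. Take a maximal $1$-separated set in the thick part, and join points at distance at most $3$. The resulting graph is connected, and only $C$ of its vertices have $a>0$. Following a simple path in it far into the end facing $\Omega^+$, we see that $|n|\le C$ within distance $1$ of the thick part.

For $y$ in a tube, let $y_j$ be the point obtained by moving a distance $j$ radially outward. Put $b(y)=\sum a(y_j)$, summed over the integers $j\ge0$ for which $y_j$ has not left the tube. Put $b=0$ on the thick part. Then $|n|\le C(1+b)$. The map $y\mapsto y_j$ expands volume by at least $e^{2j}$, so on each tube
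$$\int b\le C\int a,\qquad\int b^2\le C\int a^2.$$

*A crossed tube.* A point $x$ of its collar lies within distance $\log(1/\operatorname{inj}_Y(x))+C$ of the boundary of the collar, which is mapped into the thick part. The function $\sinh\operatorname{inj}_M$ changes by a factor of at most $e^d$ over distance $d$. Therefore
$$C^{-1}\operatorname{inj}_Y(x)\le\operatorname{inj}_M(f(x))\le\operatorname{inj}_Y(x).$$

Suppose that $y$ is in the lifted tube and $d(y,f(x))\le R$. Put $\delta=\operatorname{inj}_Y(x)$. Then $f^{-1}(B(y,R))$ projects into the part of the collar where $\operatorname{inj}_Y\le C\delta$, which has area at most $C\delta$. The multiplicity of this projection is at most the number of orbit points of $y$ within distance $4R$ of $y$. These points are $C^{-1}\delta$-separated and lie on a convex cylinder, so there are at most $C\delta^{-2}$ of them. Hence $a(y)\le C/\delta$, and Fubini's theorem gives
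$$\int_{\text{tube}}a^2\le C\int_{\text{collar}}\frac{dx}{\operatorname{inj}_Y(x)}\le C(1+\text{width}).$$

Now let $h$ vanish at inactive points. At active points let it be $C(1+a+b)(1+a)$ in crossed tubes and $C(1+a+b)$ elsewhere. The estimates above prove the lemma. ∎

We next define the sheets of the covering. The bijections below are variants of the Julg–Valette operator of a tree [JV].

Attach a new ray to $T$ at each $q\in V$, with end $\infty_q$. Call the resulting tree $T^+$, with vertex set $V^+$ and edge set $E^+$. Put
$$\mathcal S=V^+\sqcup\mathbb N,\qquad \mathcal S'=E^+\sqcup\mathbb N,$$
where $\Gamma$ acts trivially on $\mathbb N=\{0,1,\dots\}$. For $q,v\in V$ define bijections $s_q,t_v:\mathcal S\to\mathcal S'$ as follows.

- $s_q$ sends a vertex to its edge pointing toward $\infty_q$, and is the identity on $\mathbb N$.
- $t_v$ sends a vertex other than $v$ to its edge pointing toward $v$. It sends $v$ to $0$, and $j\in\mathbb N$ to $j+1$.

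Our *letters* are the permutations
$$\alpha_{q,v}=s_q^{-1}t_v,\qquad\beta_{q',q}=s_{q'}^{-1}s_q$$
of $\mathcal S$, together with their inverses. The letter $\beta_{q',q}$ translates the line from $\infty_{q'}$ to $\infty_q$ by one step. The letter $\alpha_{q,v}$ translates by one step the line which runs from $\infty_q$ to $v$ and continues through $0,1,2,\dots$. Each letter fixes everything off its line.

For $y\in\mathbb H^3$, let $r(y)\in V$ be the label of an equivariantly chosen point $x$ with $d(y,f(x))\le d(y,f(\mathbb H^2))+1$. By quasiconvexity, $f(x)\to p$ whenever $y\to p\in\Lambda$.

Suppose that a positively oriented edge $yy'$ of $\mathcal K$ crosses triangles of $f'$ with labels $v_j$ and signs $\varepsilon_j$, so that $n(y')=n(y)+\sum\varepsilon_j$. Define
$$\tau(y,y')=\beta_{r(y'),r(y)}^{\,n(y')}\prod_j\alpha_{r(y),v_j}^{\,\varepsilon_j},\qquad\tau(y',y)=\tau(y,y')^{-1}.\tag{3.1}$$
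The product may be taken in any equivariantly chosen order. On an edge without crossings,
$$\tau(y,y')=\mathrm{id}\ \text{ if }n=0,\qquad \tau(y,y')=s_{r(y')}^{-1}s_{r(y)}\ \text{ if }n=1.\tag{3.2}$$

Let $\hat{\mathcal K}$ be the following simplicial complex. Its vertices are the pairs $(y,u)$, where $y$ is a vertex of $\mathcal K$ and $u\in\mathcal S$. Its simplices are the lifts of simplices of $\mathcal K$ which are compatible with $\tau$ on every edge. The projection $\pi:\hat{\mathcal K}\to\mathbb H^3$ is locally injective. With the lifted path metric, each component of $\hat{\mathcal K}$ is complete, and a ball contains a number of vertices bounded in terms of its radius.

Call $(y,u)$ *singular* if the boundary of some triangle at $y$ does not lift to a closed path at $(y,u)$. On the open star of a nonsingular vertex, $\pi$ is a homeomorphism onto an open star.

For $e\in E$, take the union of the triangles of $\mathcal L$ with labels on one side of $e$. Let $z_e$ be the image under $f'$ of its boundary. This locally finite $1$-cycle lies in the $2$-neighborhood of $e^*$ and is homologous to $\pm e^*$ there.

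**Proposition 3.3.** *There is an equivariant set $\mathcal E_N$ of vertices of $\hat{\mathcal K}$, of mass at most $C(1+w)$, such that every $(y,u)\notin\mathcal E_N$ satisfies one of the following.*

(a) *Every closed path of at most $N$ edges at $y$ lifts to a closed path at $(y,u)$.*

(b) *The element $e=s_{r(y)}(u)$ belongs to $E$, and such a path lifts to a closed path if and only if its linking number with $z_e$ is zero.*

*Proof.* If $y$ is inactive, then (a) holds for all $u$ by (3.2).

Let $y$ be active. Let $A\subset V$ consist of the labels counted by $J(y)$ and the values of $r$ at the vertices in $B(y,N)$. Then $|A|\le C(1+J(y))$. Transport along a path of at most $N$ edges from $y$ is a word in letters with indices in $A$, of length at most $L=C(1+m(y)+|n(y)|)$.

Consider the smallest subtree of $T^+$ containing the rays attached at the points of $A$. Cutting it at $A$ and at its branch points gives at most $3|A|$ segments and rays. Regard $\mathbb N$ as one further ray, and call all of these *pieces*. Put $(y,u)$ in $\mathcal E_N$ if $u$ lies in a piece within distance $L$ of one of its endpoints. There are at most $CL|A|$ such $u$, so Lemma 3.2 gives the bound on the mass.

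An element $u$ lying in no piece is fixed by all our letters. Every other non-exceptional $u$ stays in the interior of its piece throughout the word. Each letter translates this interior by $0$ or $\pm1$, so it remains to compute the total translation.

If the piece is $\mathbb N$, the total along a closed path is $\sum\varepsilon_j=0$. Otherwise let $e=s_{r(y)}(u)$, which is an edge of the piece. Let $\mathbf 1$ be the indicator function of one side of $e$ in $T^+$, ends included. The letter $\alpha_{q,v}$ translates by $\mathbf 1(v)-\mathbf 1(\infty_q)$, and $\beta_{q',q}$ translates by $\mathbf 1(\infty_q)-\mathbf 1(\infty_{q'})$. By (3.1), an edge $y'y''$ contributes
$$n(y')\mathbf 1(\infty_{r(y')})-n(y'')\mathbf 1(\infty_{r(y'')})+\sum_j\varepsilon_j\mathbf 1(v_j).$$
Along a closed path only $\sum\varepsilon_j\mathbf 1(v_j)$ survives. If $e$ is on an attached ray, then $\mathbf 1$ is constant on $V$, the sum vanishes, and (a) holds. If $e\in E$, the sum is, up to sign, the linking number with $z_e$, and (b) holds. ∎

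In case (b), a singular vertex has $d(y,e^*)\le3$. For each $y$ the map $u\mapsto s_{r(y)}(u)$ is injective. Moreover, by the volume formula for a tube,
$$\operatorname{mass}\{(y,e): y\text{ a vertex of }\mathcal K,\ e\in E,\ d(y,e^*)\le t\}=\theta\pi\sinh^2t\cdot\ell(\lambda).\tag{3.3}$$
Taking $N=3$ and using $w\le\ell(\lambda)$, we obtain
$$\operatorname{mass}\{\text{singular vertices}\}\le C(g)(1+\ell(\lambda)).\tag{3.4}$$

Finally, we place $\tilde X$ at the ideal boundary of $\hat{\mathcal K}$.

**Lemma 3.4.** *One can assign equivariantly to each $x\in\tilde X$ a section $\sigma_x$ of $\pi$, defined on the points of $\mathbb H^3$ near $W(x)$ and avoiding singular vertices, so that:*

(1) *for $x'$ near $x$, we have $\sigma_{x'}=\sigma_x$ near $W(x')$;*

(2) *if $x\ne x'$ and $W(x)=W(x')$, then $\sigma_x$ and $\sigma_{x'}$ are disjoint near this point.*

*Proof.* We use the description in §2.1 and specify the sheet over each vertex $y$ near $W(x)$. If $x\in\Omega^+\times\{u\}$, take $u$. If $x\in\Omega^-\times\{e\}$, take $s_{r(y)}^{-1}(e)$. These choices are compatible with $\tau$ by (3.2).

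If $x$ lies on the copy of $I(u,e)$, take $u$. Near $W(x)$, all labels of triangles and all values of $r$ lie on the side of $e$ opposite to $u$. Hence every letter occurring there fixes $u$, and $s_{r(y)}^{-1}(e)=u$. This proves compatibility with $\tau$, and also (1). Assertion (2) follows because $s_{r(y)}$ is a bijection and $u$ determines $e$ over a given point of $\Lambda$. ∎

## 4. The size of the exotic Bers slices

Let $D$ be a round disc. For $t\ge0$, let $H_t(D)$ be the set of points of $H(D)$ at distance greater than $t$ from its boundary plane. A *lift* of $H_t(D)$ is a continuous section of $\pi$ over it which agrees with $\sigma_x$ near $W(x)$ for every $x\in D$. Call $D$ *clear* if $H(D)$ has a lift, and denote the image of this lift by $\hat H(D)$.

Two sections over a connected set agree everywhere if they agree at one point. Intersections of half-spaces are convex, and two half-spaces meet exactly when their discs do. So by Lemma 3.4, clear discs satisfy
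$$\hat H(D)\cap\hat H(D')\ne\emptyset\iff D\cap D'\neq\emptyset,\tag{4.1}$$
and in that case the lifts agree on $H(D)\cap H(D')$.

We shall also replace a path of bounded length in $\hat{\mathcal K}$ by an edge path of bounded length within distance $1$ of it. This is done by simplicial approximation of its projection.

**Lemma 4.1.** *Let $D$ be a round disc whose closure lies in a round disc, and let $t$ be the infimum of the $s\ge0$ for which $H_s(D)$ has a lift. Then $t<\infty$, and $D$ is clear if $t=0$.*

*If $t>0$, there are a clear disc $D'\subset D$ and a singular vertex within distance $2$ of $\hat H(D')$. If $t\ge10$, this vertex belongs to $\mathcal E_N$ for all $N\ge N_0$, where $N_0$ is an absolute constant.*

*Proof.* The sections $\sigma_x$, $x\in\overline D$, patch together over a neighborhood of $W(\overline D)$. This neighborhood contains $H_s(D)$ for large $s$, so $t<\infty$. By uniqueness, $H_t(D)$ has a lift. The lift preserves lengths of paths, so it extends to the closure in $\mathbb H^3$. Near $W(\partial D)$ it agrees with the patched section.

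Let $t>0$. Suppose that $\pi$ were a local homeomorphism at every point of this extended lift. The section would then extend over a neighborhood of the compact closure of $H_t(D)$ in $\mathbb H^3\cup\hat{\mathbb C}$, and hence over $H_s(D)$ for some $s<t$. This is impossible. So the lift of some $z\in\partial H_t(D)$ lies in a simplex with a singular vertex $(y,u)$. The complement of $H_t(D)$ is convex, so $H_t(D)$ contains a half-space tangent to its boundary at $z$. This half-space gives $D'$.

Suppose now that $t\ge10$ and $(y,u)\notin\mathcal E_N$. Then case (b) of Proposition 3.3 holds, and $e^*$ passes within distance $4$ of $z$. At that point of $e^*$, the distance $d$ to the plane $\partial H(D)$ is at least $t-4$. Along a geodesic we have $(\sinh d)''=\sinh d$. So in one direction along $e^*$, $d$ exceeds $t+10$ after length $20$.

The circle of radius $5$ around $e^*$ at this last point lies in $H_t(D)$. It can be joined to $z$ in the closure of $H_t(D)$ by a path of absolutely bounded length. Go out along this path, round the circle, and back. The resulting loop lifts to a closed loop, but the corresponding edge path at $y$ links $z_e$ once. This contradicts (b) when $N$ is large enough. ∎

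Let $\mathcal Z$ be an equivariant set of vertices of $\hat{\mathcal K}$, and let $R>0$. Consider the clear discs $D$ of $\rho$-diameter at most $2$ such that $\hat H(D)$ comes within distance $R$ of $\mathcal Z$. Let $X(\mathcal Z,R)$ be the set of points of $\tilde X$ within $\rho$-distance $R$ of such a disc.

**Lemma 4.2.** *The expected $\rho$-area of $X(\mathcal Z,R)$ in a fundamental domain is at most $C(R)\operatorname{mass}(\mathcal Z)$.*

*Proof.* Fix $\hat z\in\mathcal Z$. If $\hat H(D)$ comes within distance $R$ of $\hat z$, it contains one of the boundedly many vertices within distance $R+4$ of $\hat z$. By (4.1), the discs whose lifted half-spaces contain a given vertex intersect pairwise, so they lie in one $\rho$-ball of radius $4$. Thus the part of $X(\mathcal Z,R)$ arising from $\hat z$ has area at most $C(R)$. The mass transport principle finishes the proof. ∎

**Proposition 4.3.** *For $\varphi\in B_\lambda(X)$ we have $\mathcal A\le C(g)(1+\ell(\lambda))$.*

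*Proof.* Let $\mathcal Z$ be the set of singular vertices, and suppose that $W$ is not injective on $O=B_\rho(x,R_1)$. We show that $x\in X(\mathcal Z,R)$ for an absolute constant $R$. The proposition then follows from Lemmas 2.4 and 4.2 and from (3.4).

If $D(x')$ is not clear for some $x'\in O$, Lemma 4.1 applies. So assume that all these discs are clear.

Put $\nu=\nu_{F(x)}$. There is an absolute $\delta>0$ such that, for each $x'\in O$, the disc $W(D(x'))$ contains the $\nu$-disc of radius $\delta$ about $W(x')$. Let $H'(x')$ be the half-space over this smaller disc. Choose an absolute $R_2$ so that $B=B(F(x),R_2)$ meets the half-space over every $\nu$-disc of radius $\delta/2$. Let $\hat y\in\hat H(D(x))$ lie over a point of $B\cap H'(x)$.

Suppose that no singular vertex lies within distance $2R_2+2$ of $\hat y$. Continuation over concentric balls, as in Lemma 4.1, gives a section $\sigma$ over $B$ through $\hat y$. Say that $x'\in O$ is *matched* if $\sigma$ agrees with the lift of $H(D(x'))$ on the convex set $B\cap H'(x')$.

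For $x''$ near $x'$, the two lifts agree on their common domain by (4.1), and $B\cap H'(x')\cap H'(x'')$ is nonempty. So being matched is a locally constant property. Since $x$ is matched, all points of $O$ are.

If $x_1,x_2\in O$ have the same image under $W$, then $H'(x_1)=H'(x_2)$ and the two lifts agree on this half-space. Lemma 3.4(2) gives $x_1=x_2$. This contradicts the choice of $x$. Hence a singular vertex lies within distance $2R_2+2$ of $\hat H(D(x))$, as required. ∎

We can now prove the two main theorems.

**Theorem 4.4.** *There is a constant $C_g$, depending only on $g$, such that for every $X\in T_g$, every integral lamination $\lambda$ and every $\varphi\in B_\lambda(X)$,*
$$\|\varphi\|\le\tfrac32\mathcal A\le C_g\,(1+\operatorname{Ext}_X(\lambda)).$$

*Proof.* Proposition 4.3 and (2.2) give $\mathcal A\le C(g)\bigl(1+\sqrt{\mathcal A\operatorname{Ext}_X(\lambda)}\bigr)$. Solving for $\mathcal A$ gives the second inequality. The first follows from (2.2). ∎

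**Theorem 4.5.** *For every $X\in T_g$,*
$$\lim_{\lambda\to\infty}\ \frac{\sup\{\|\varphi\|:\varphi\in B_\lambda(X)\}}{\operatorname{Ext}_X(\lambda)}=2\pi^2.$$

*Proof.* The lower bound is given by the points $c_\lambda$ of Theorem 2.3. For the upper bound, consider a sequence $\lambda\to\infty$ and points $\varphi\in B_\lambda(X)$. We may assume that $\|\varphi\|\ge\operatorname{Ext}_X(\lambda)$. It suffices to prove
$$\|\varphi\|\le(\pi+o(1))\,\ell(\lambda),\tag{4.2}$$
since $\ell(\lambda)^2\le(2+o(1))\|\varphi\|\operatorname{Ext}_X(\lambda)$ by (2.2) and Theorem 2.3.

*Step 1: the exceptional set is small.* By (2.2), the map $F$ is $O(\|\varphi\|^{1/2})$-Lipschitz for $\rho_X$. So the image of $X$ in $M$ has diameter $O(\|\varphi\|^{1/2})$, and it is not contained in a Margulis tube. Each curve of $\lambda$ has a representative of length $O(\|\varphi\|)$ in this image.

A curve of $\lambda$ crossing a collar has length at least $1$ in $M$. By thinness of triangles, a closed geodesic of length at least $1$ lies within distance $C\log(2+l)$ of any freely homotopic loop of length $l$. Hence $\operatorname{inj}_M\ge\exp(-O(\|\varphi\|^{1/2}))$ along this curve. Where it crosses the core of a collar, $\operatorname{inj}_M\le Ce^{-\text{width}/2}$. Therefore $w=O(\|\varphi\|^{1/2})$. By Proposition 3.3, $\mathcal E_N$ has mass $o(\|\varphi\|)$ for each fixed $N$.

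*Step 2: local coordinates.* Fix a small $\eta>0$ and a large $P$. Call $x$ *flat* if $|\varphi|\ge\eta\|\varphi\|\rho_X^2$ at $x$. The other points have $|\varphi|$-area $O(\eta\|\varphi\|)$ in $X$.

At a flat point take a coordinate $z$, centered at $x$, with $\varphi=-\frac12dz^2$. In this coordinate the Schwarzian derivative of $W$ tends to $-\frac12$ on compact sets, uniformly in $x$. Hence, after a Möbius normalization, there is a coordinate $\zeta$ centered at $x$ such that
$$W=e^\zeta,\qquad 2|\varphi|=(1+o(1))|d\zeta|^2\qquad\text{on }|\zeta|\le4P.$$
We choose these coordinates equivariantly.

Let $\Psi(\zeta,t)$ be the point at distance $t$ from the axis $0\infty$ on the normal ray ending at $e^\zeta$. The volume element is $\sinh t\cosh t\,dt\,|d\zeta|^2$.

For $|\zeta|\le3P$, let $D_\zeta$ be the round disc at $\zeta$ whose image has center $e^\zeta$ and radius $|e^\zeta|/4$. It has $\rho$-diameter at most $2$ and lies within $\rho$-distance $O(P)$ of $x$. Choose a smaller disc $D'_\zeta$ in the same way, with an absolute ratio of radii, so that $H(D'_\zeta)\subset H_{10}(D_\zeta)$. Choose an absolute $t_1>1$ so that $\Psi(\zeta,t)\in H(D'_\zeta)$ for $t\ge t_1$.

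Fix $N\ge N_0$ and $R$, both large in terms of $P$. Call a flat point *regular* if it is not in $X(\mathcal E_N,R)$. By Lemma 4.2 and Step 1, the other flat points have expected $|\varphi|$-area $o(\|\varphi\|)$.

For regular $x$, Lemma 4.1 shows that all the discs $D'_\zeta$ are clear. Their lifted half-spaces contain no vertex of $\mathcal E_N$. By (4.1), $\Psi$ lifts to a continuous injective map $\hat\Psi$ on $\{|\zeta|\le3P,\ t\ge t_1\}$. Let $\mathcal P(x)$ be the set of vertices of $\hat{\mathcal K}$ in
$$\hat\Psi\bigl(\{|\zeta|\le P\}\times[t_1,t_1+1]\bigr).$$

*Step 3: each vertex of $\mathcal P(x)$ determines a geodesic near the axis.* Let $(y,u)=\hat\Psi(\zeta,t)$ be such a vertex. Keeping $t$ fixed, move from $\zeta$ to $2P$, go once round the axis, and return along the same path in $\mathbb H^3$. The lift of this loop ends at $\hat\Psi(\zeta+2\pi i,t)\ne(y,u)$. The same holds with $-2P$ in place of $2P$.

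Both loops have length bounded in terms of $P$. So case (b) of Proposition 3.3 holds at $(y,u)$, and both circles link $z_e$, where $e=s_{r(y)}(u)$. Thus $e^*$ passes within an absolutely bounded distance of the points of the axis at levels $\operatorname{Re}\zeta=\pm2P$. Near $y$ it is therefore within $\delta=O(e^{-P})$ of the axis, and
$$t_1-\delta\le d(y,e^*)\le t_1+1+\delta.$$
Put $\Delta_\delta=\sinh^2(t_1+1+\delta)-\sinh^2(t_1-\delta)$. By (3.3), the union of all the sets $\mathcal P(x)$ has mass at most $\theta\pi\Delta_\delta\,\ell(\lambda)$.

*Step 4: counting.* Let each regular point $x$ send unit weight to each vertex of $\mathcal P(x)$, and integrate in $x$ with respect to $2|\varphi|$.

The region $\{|\zeta|\le P\}\times[t_1,t_1+1]$ has volume $\pi P^2\Delta_0/2$. The number of vertices over it, counted with multiplicity, has expectation $\theta\pi P^2\Delta_0/2$ and is always bounded in terms of $P$. So the expected weight leaving a fundamental domain is at least
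$$(1-O(\eta)-o(1))\,\|\varphi\|\,\theta\pi P^2\Delta_0.$$

Suppose that a vertex lies in both $\mathcal P(x)$ and $\mathcal P(x')$. The corresponding discs $D'_\zeta$ meet, by (4.1). Hence all such $x'$ lie in one flat disc of radius $P+2$ for the metric $|2\varphi|^{1/2}$. Each vertex thus receives weight at most $\pi(P+2)^2$. Mass transport and Step 3 give
$$(1-O(\eta)-o(1))\,\|\varphi\|\le\pi\Bigl(1+\frac2P\Bigr)^2\frac{\Delta_\delta}{\Delta_0}\,\ell(\lambda).$$
Passing to the limit along the sequence, and then letting $\eta\to0$ and $P\to\infty$, we obtain (4.2). ∎

**Corollary 4.6.** *Every $B_\lambda(X)$, and hence every component of $\operatorname{int}K(X)$, is bounded in $Q(X)$. The bound is uniform for $X$ in a compact subset of $T_g$. Moreover, for $\varphi\in B_\lambda(X)$ and every closed curve $\gamma$,*
$$\ell(\gamma)^2\le C_g\operatorname{Ext}_X(\gamma)\,(1+\operatorname{Ext}_X(\lambda)).$$

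*Proof.* By Theorems 2.1 and 2.2, each component lies in a single $B_\lambda(X)$. The first two assertions follow from Theorem 4.4 and the continuity of extremal length. The last follows from Theorem 4.4 and $\ell(\gamma)^2\le\mathcal A\operatorname{Ext}_X(\gamma)$. ∎
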